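\documentclass[11pt]{article}
\usepackage{geometry,cite,enumerate}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\cE}{\mathcal E}
\newcommand{\cD}{\mathcal D}
\newcommand{\cS}{\mathcal S}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\dist}{dist}
\numberwithin{equation}{section}

\title{Thin film reduction and stripe formation for the Ginzburg-Landau energy with dipolar interaction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the three-dimensional Ginzburg-Landau energy with dipolar interaction in a bounded film of small thickness $\delta$. We reduce it to a two-dimensional energy without any bound on the order parameter or condition at the film edge. We then identify the ground states in terms of an explicit length $w_\delta$, exponentially large in $1/\delta$. Samples much smaller than $w_\delta$ are asymptotically in a single phase. For samples much larger than $w_\delta$ we find the ground state energy with its exact prefactor, and we prove that near most points every almost minimizer is close to straight periodic stripes of width $w_\delta$. The proof combines a $\Gamma$-limit at the critical scaling with a sharp inequality valid at every film thickness: among all periodic planar domain patterns with a given wall length per unit area, equal stripes have the least dipolar energy.
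\end{abstract}

\section{Introduction}

In a film polarized perpendicularly to its plane, short-range forces favor a uniform state, while dipolar forces favor alternating domains. The classical description of the outcome compares the energies of a few candidate patterns. At zero applied field it selects parallel stripes, whose width grows exponentially as the film becomes thinner \cite{KE,KG,NV}. Our aim is to derive this picture from the three-dimensional Ginzburg-Landau theory without an ansatz.

Let $\Omega\subset\R^3$ be a film of thickness $\delta$, and let $\phi\in H^1(\Omega)$ be the order parameter, extended by zero. In dimensionless form the energy is
\begin{equation}\label{E3}
\cE(\phi)=\int_\Omega\Big(\frac12|\nabla\phi|^2+W(\phi)\Big)
+\frac\gamma2\int_{\R^3}\big(\partial_z\phi\,(-\Delta)^{-1}\partial_z\phi-\phi^2\big),
\end{equation}
where $W(s)=\frac14(1-s^2)^2$ and $\gamma>0$ is the dipolar strength. Muratov \cite[Theorem 2.1]{M} showed that $\cE$ is asymptotically equivalent to a two-dimensional non-local energy, with errors that depend on $\|\phi\|_{L^\infty}$. For samples of lateral size $\ell\to\infty$ and $\delta=\lambda/(\gamma\ln\ell)$, he found the threshold $\lambda_c=2\sqrt2\pi/3$ for the loss of the uniform state \cite[Corollaries 2.6 and 2.7]{M}. That result assumes $|\phi|\le1$ everywhere and $\phi=1$ near the edge, and it does not identify the pattern that appears above the threshold.

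The closest further results concern the analogous micromagnetic energy. Kn\"upfer, Muratov and Nolte \cite{KMN} determined the minimal energy and the wall length above the threshold up to multiplicative constants, in a periodic setting. They left open the $\Gamma$-limit at the critical scaling. Brietzke and Kn\"upfer \cite{BK} located the onset of domain formation in bounded convex samples, again up to constants. For sharp interface energies the critical $\Gamma$-limit is known \cite{MS,CN,KS}. Optimality of stripes has been proved for interactions that decay faster than the dipolar one \cite{GS,DR}, and for the dipolar Ising model among patterns with straight walls \cite{FG}.

We first prove a thin film reduction that holds on all of $H^1(\Omega)$, uniformly in the lateral size, and contains no $L^\infty$ norm. We then continue the reduction to a sharp interface energy without parameters, which we minimize exactly. As a result, the ground states of large samples consist locally of stripes of width
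\begin{equation}\label{w}
w_\delta:=\frac{\pi^2}{\sqrt2}\,e^{-\gamma_E}\exp\Big(\frac{2\sqrt2\,\pi}{3\gamma\delta}\Big),
\end{equation}
where $\gamma_E$ is Euler's constant. Their energy per unit area, relative to the uniform state, is $-(1+o(1))\gamma\delta^2/(\pi w_\delta)$. For the diffuse energy $\cE$ these statements are asymptotic. We do not prove that its minimizers are exactly one-dimensional at a fixed $\delta>0$, or that the stripe direction is constant across the sample.

The sharp interface inequality is obtained by writing the dipolar energy as a superposition of Yukawa energies. Each of these is estimated with a trial potential that depends on the distance to the domain walls. This is the method of interior parallels \cite{N,P,PW}. Here the curvature terms that it produces cancel when summed over all domains, and only small bubbles need a separate argument. A recent preprint of Reggiani \cite{R} concerns global minimality of lamellae for isotropic Ohta-Kawasaki and Yukawa energies. We have not seen its statements or proofs. Our Yukawa inequality, Proposition \ref{p:Y}, may overlap with it, and we claim no priority for that proposition.

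Sec.~\ref{s:main} contains the precise statements and Sec.~\ref{s:pre} the auxiliary estimates. Theorems \ref{t:red}, \ref{t:gamma} and \ref{t:stripes} are proved in Secs.~\ref{s:red}--\ref{s:stripes}. In Sec.~\ref{s:rest} they are combined to describe the ground states of $\cE$.

\section{Main results}\label{s:main}

Fix $\gamma>0$ and a bounded open set $D\subset\R^2$ with $C^2$ boundary. For $\ell\ge1$ and $\delta>0$, let $\Omega$ be any open set with
\[
\Omega_0:=\ell D\times(0,\delta)\subset\Omega\subset(\ell D+B_\delta)\times(0,\delta).
\]
Points of $\R^3$ are written $(x,z)$ with $x\in\R^2$, and $\bar\phi(x)=\delta^{-1}\int_0^\delta\phi(x,z)\,dz$ for $x\in\ell D$. Set
\[
\kappa(\rho):=2\rho^3\Big(\frac1\rho-\frac1{\sqrt{1+\rho^2}}\Big),\qquad
\omega_\delta(x):=\int_{\R^2\setminus\ell D}\frac{\kappa(|x-y|/\delta)}{|x-y|^3}\,dy.
\]
The function $\kappa$ increases from $0$ to $1$, with $\kappa\le2\rho^2$ and $1-\kappa=O(\rho^{-2})$. For $f\in H^1(\ell D;[-1,1])$ the reduced energy is
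\begin{multline}\label{E2}
E(f):=\int_{\ell D}\Big(\frac12|\nabla f|^2+W(f)\Big)
-\frac{\gamma\delta}{16\pi}\int_{\ell D}\int_{\ell D}\frac{(f(x)-f(y))^2}{|x-y|^3}\,dx\,dy\\
+\frac{\gamma\delta}{8\pi}\int_{\ell D}(1-f^2)\,\omega_\delta.
\end{multline}
As in \cite{BK}, we measure the energy from that of the uniform state. The cutoff used in \cite{M} is then replaced by the last, non-negative term in \eqref{E2}.

\begin{theorem}\label{t:red}
There are $C,\delta_0>0$, depending only on $\gamma$ and $D$, such that the following holds for all $\delta\le\delta_0$ and $\ell\ge1$.
\begin{enumerate}[(i)]
\item Let $\phi\in H^1(\Omega)$, and let $f$ be the $z$-average of $\max\{-1,\min\{\phi,1\}\}$. Then
\[
\cE(\phi)-\cE(1)\ge\delta E(f)+\tfrac14\|\phi-f\|_{L^2(\Omega_0)}^2-C\delta^3\|\nabla f\|_{L^2(\ell D)}^2-C\delta^2\ell.
\]
\item Let $f\in H^1_{loc}(\R^2;[-1,1])$ and $\phi(x,z)=f(x)$ in $\Omega$. Then
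\[
\cE(\phi)-\cE(1)\le\delta E(f)+C\delta^3\|\nabla f\|_{L^2(\ell D)}^2+C\delta^2\ell+\delta\|\nabla f\|^2_{L^2((\ell D+B_\delta)\setminus\ell D)}.
\]
\end{enumerate}
\end{theorem}

Next we take $w_\delta/2$ as the unit of length. With $\sigma_0=2\sqrt2/3$, put
\begin{equation}\label{par}
\eps:=\frac2{w_\delta},\qquad\eta:=\frac{\gamma\delta}\pi,\qquad
\Lambda_\eps:=\frac{\sigma_0}\eta=\ln\frac1\eps+c_*,\qquad c_*:=\gamma_E+\ln\frac{2\sqrt2}{\pi^2}.
\end{equation}
Throughout, $T$ denotes a flat two-dimensional torus, and functions on $T$ are identified with periodic functions on $\R^2$. If $U=T$ or $U\subset\R^2$ is bounded and open, and $f\in H^1(U;[-1,1])$, we define
\begin{align*}
M_\eps(f)&:=\frac1{\sigma_0}\int_U\Big(\frac\eps2|\nabla f|^2+\frac{W(f)}\eps\Big),\\
A_f(\rho)&:=\frac1{16}\int_{\mathbb S^1}\int_{\{x:\,[x,x+\rho e]\subset U\}}(f(x+\rho e)-f(x))^2\,dx\,de,\\
F_\eps(f)&:=\Lambda_\eps M_\eps(f)-\int_0^\infty A_f(\rho)\,\frac{d\rho}{\rho^2}.
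\end{align*}
For $U=T$ the inner integral in $A_f$ is over all of $T$. We write $F_\eps(f;U)$ when the set needs to be specified. Apart from edge terms, $F_\eps$ is $\eps E/\eta$ in the new variables.

For $u\in BV(T;\{\pm1\})$, let $P(u)=\frac12\int_T|\nabla u|$ be the wall length, and define $A_u$ as above. With $c_0:=1+\ln(2/\pi)$, set
\begin{equation}\label{F0}
F_0(u):=c_0P(u)+\int_0^1\big(\rho P(u)-A_u(\rho)\big)\frac{d\rho}{\rho^2}-\int_1^\infty A_u(\rho)\,\frac{d\rho}{\rho^2}.
\end{equation}
The first integrand is non-negative, and $F_0(u)=+\infty$ is allowed. Up to normalization and a multiple of the perimeter, this is the limit energy of \cite{MS,CN,KS}, in the autocorrelation form of \cite{KS}. The next theorem answers the scalar version of the question raised after \cite[Theorem 3.7]{KMN}.

\begin{theorem}\label{t:gamma}
On a fixed torus $T$, the energies $F_\eps$ $\Gamma$-converge to $F_0$ as $\eps\to0$:
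\begin{enumerate}[(i)]
\item If $f_\eps\in H^1(T;[-1,1])$ and $\sup F_\eps(f_\eps)<\infty$, then along a subsequence $f_\eps\to u\in BV(T;\{\pm1\})$ in $L^1$, and $\liminf F_\eps(f_\eps)\ge F_0(u)$.
\item For every $u\in BV(T;\{\pm1\})$ there are $f_\eps\in H^1(T;[-1,1])$ with $f_\eps\to u$ in $L^1$, $M_\eps(f_\eps)\to P(u)$ and $\limsup F_\eps(f_\eps)\le F_0(u)$.
\end{enumerate}
\end{theorem}

A \emph{stripe pattern of width $w$} is a function $\sgn\sin(\pi(e\cdot x+t)/w)$ with $e\in\mathbb S^1$ and $t\in\R$. Let $\cS$ be the set of stripe patterns of width $2$. We measure the local distance to $\cS$ by
\[
\Theta_R[f](x):=\min_{s\in\cS}\frac1{\pi R^2}\int_{B_R(x)}|f-s|.
\]
In a periodic film of thickness $\delta$, the dipolar term of \eqref{E3} for a $z$-independent pattern $u$ equals $-\pi^{-1}\gamma\delta^2S_\delta(u)$ per period (see Lemma \ref{l:slab}), where
\[
S_\delta(u):=\int_0^\infty\kappa(\rho/\delta)A_u(\rho)\,\frac{d\rho}{\rho^2}.
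\]

\begin{theorem}\label{t:stripes}
Let $T$ be any flat torus and $u\in BV(T;\{\pm1\})$.
\begin{enumerate}[(i)]
\item Let $\delta>0$ be arbitrary and $P(u)>0$. Then $S_\delta(u)/|T|$ is at most the value of $S_\delta$ per unit area for a stripe pattern of width $|T|/P(u)$. Equality holds only if $u$ is such a pattern.
\item We have $F_0(u)\ge-\frac12|T|$, with equality if and only if $u\in\cS$. Moreover, for all $R,\theta>0$ there is $K\ge1$, independent of $T$ and $u$, such that
\begin{equation}\label{stab}
\int_T\Theta_R[u]\le\theta|T|+K\Big(F_0(u)+\frac12|T|\Big).
\end{equation}
\end{enumerate}
\end{theorem}

By part (i), in the sharp interface model of Kooy and Enz \cite{KE} with rigid perpendicular magnetization and zero field, no periodic pattern has lower energy per unit area than the optimal stripes. This holds for every thickness and every wall energy.

We now return to the three-dimensional energy. All infima below are over the whole of $H^1(\Omega)$.

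\begin{theorem}\label{t:ground}
Let $\delta\to0$ and $\ell=\ell_\delta\ge1$.
\begin{enumerate}[(i)]
\item Suppose $\ell/w_\delta\to0$. Then $\inf\cE=\cE(1)+O(\delta^2\ell)$. If $\cE(\phi_\delta)\le\cE(1)+O(\delta^2\ell)$, then, up to subsequences, $\bar\phi_\delta(\ell\,\cdot)$ converges in $L^2(D)$ to a function equal to $1$ or $-1$ on each component of $D$.
\item Suppose $\ell/w_\delta\to\infty$. Then
\begin{equation}\label{asym}
\inf\cE=\cE(1)-(1+o(1))\,\frac{\gamma\delta^2}{\pi w_\delta}\,|\ell D|.
\end{equation}
Let $\cE(\phi_\delta)\le\inf\cE+o(\delta^2\ell^2/w_\delta)$, and put $v_\delta=\bar\phi_\delta(\cdot/\eps)$ on $U=\eps\ell D$ and $v_\delta=0$ elsewhere. Then
\begin{equation}\label{local}
\frac1{|U|}\int_U\Theta_R[v_\delta]\to0\qquad\text{for every }R>0.
\end{equation}
\end{enumerate}
\end{theorem}

In the scaling of \cite{M} this reads as follows.

\begin{corollary}\label{c:lambda}
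Let $\ell\to\infty$ and $\delta=\lambda/(\gamma\ln\ell)$. If $0<\lambda<\lambda_c$, the conclusions of Theorem \ref{t:ground}(i) hold. If $\lambda>\lambda_c$, those of Theorem \ref{t:ground}(ii) hold, and
\[
\inf\cE=-(1+o(1))\,\frac{\sqrt2\,e^{\gamma_E}}{\pi^3}\,\gamma\delta^2\,|D|\,\ell^{\,2-\lambda_c/\lambda}.
\]
\end{corollary}

\section{Preliminaries}\label{s:pre}

We write the last term of \eqref{E3} as $-\frac\gamma2N(\phi)$. If $(k,m)$ is dual to $(x,z)$, the quadratic form $N$ has Fourier symbol $|k|^2/(|k|^2+m^2)$. Let $B$ be the associated operator on $L^2(\R^2\times(0,\delta))$, so that $N(\psi)=\langle B\psi,\psi\rangle$ and $0\le B\le1$. The norm in this space is denoted by $\|\cdot\|$. The edge layer
\[
\Sigma:=\{x:\dist(x,\partial(\ell D))<\delta\}\times(0,\delta)
\]
contains $\Omega\setminus\Omega_0$, and $|\Sigma|\le C\delta^2\ell$ for $\delta\le1$.

\begin{lemma}\label{l:slab}
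If $\psi\in L^2(\Omega)\cap H^1(\Omega_0)$ is extended by zero, then
\begin{equation}\label{B}
\|B\psi\|\le\tfrac\delta2\|\nabla\psi\|_{L^2(\Omega_0)}+\tfrac32\|\psi\|_{L^2(\Sigma)}.
\end{equation}
If $f\in L^2(\R^2;[-1,1])$ is regarded as a function on $\R^2\times(0,\delta)$, then $|Bf|\le2$ and
\begin{equation}\label{Nf}
N(f)=\frac{\delta^2}{8\pi}\int_{\R^2}\int_{\R^2}\kappa\Big(\frac{|x-y|}\delta\Big)\frac{(f(x)-f(y))^2}{|x-y|^3}\,dx\,dy.
\end{equation}
\end{lemma}

\begin{proof}
After Fourier transformation in $x$, the operator $B$ has kernel $\frac12|k|e^{-|k||z-z'|}$, whose norm on $L^2(0,\delta)$ is at most $\delta|k|/2$. With $\zeta(x)=\min\{1,\delta^{-1}\dist(x,\R^2\setminus\ell D)\}$ we get
$\|B\psi\|\le\frac\delta2\|\nabla_x(\zeta\psi)\|+\|(1-\zeta)\psi\|$, which gives \eqref{B}.

For $z$-independent $f$, the function $Bf(\cdot,z)$ is obtained from $f$ by the multiplier $1-\frac12(e^{-|k|z}+e^{-|k|(\delta-z)})$. Poisson kernels are probability densities, so $|Bf|\le2$. The integral of this multiplier over $z\in(0,\delta)$ is $\delta-(1-e^{-\delta|k|})/|k|=\widehat J(0)-\widehat J(k)$, where
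$J(x)=\frac1{2\pi}\big(|x|^{-1}-(|x|^2+\delta^2)^{-1/2}\big)$.
Hence $N(f)=\frac12\iint J(x-y)(f(x)-f(y))^2$, which is \eqref{Nf}.
\end{proof}

Since $\omega_\delta(x)\le C/(\delta+\dist(x,\partial(\ell D)))$, we also have, for $\delta\le\frac12$,
\begin{equation}\label{omega}
\int_{\ell D}\omega_\delta\le C\ell\ln(\ell/\delta).
\end{equation}
The following lemma is a form of the interpolation argument in \cite{DKO,KMN} and \cite[Lemma 6.1]{M}.

\begin{lemma}\label{l:A}
For $f\in H^1(U;[-1,1])$ and $M=M_\eps(f)$,
\begin{equation}\label{A}
A_f(\rho)\le\frac\pi{16}\rho^2\|\nabla f\|_{L^2(U)}^2\le\frac{\rho^2}\eps M,\qquad A_f(\rho)\le\rho M,\qquad A_f(\rho)\le\frac\pi2|U|.
\end{equation}
Consequently,
\begin{equation}\label{coer}
F_\eps(f;U)\ge\Big(\ln\frac1s-2\Big)M-\frac{2|U|}s\qquad\text{for all }s\ge\eps.
\end{equation}
On a torus, $A_u(\rho)\le\rho P(u)$ for $u\in BV(T;\{\pm1\})$, and $|A_f-A_g|\le\pi\|f-g\|_{L^1}$ whenever $|f|,|g|\le1$.
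\end{lemma}

\begin{proof}
The first bound follows by integrating $\nabla f$ along segments, and the third is immediate. Let $\Psi(s)=s-s^3/3$. The integral of $1-s^2$ over an interval of length $h\le2$ in $[-1,1]$ is at least $h^2-h^3/3\ge h^2/3$. Therefore $(s-t)^2\le3|\Psi(s)-\Psi(t)|$ on $[-1,1]^2$. Since $\int_{\mathbb S^1}|e_1|\,de=4$, this gives
\begin{equation}\label{MM}
A_f(\rho)\le\frac34\rho\int_U|\nabla\Psi(f)|\le\rho M,
\end{equation}
where the last step is Young's inequality. The bound for $A_u$ is obtained in the same way, and the Lipschitz bound by factoring a difference of squares. For \eqref{coer}, use the three bounds in \eqref{A} on $(0,\eps)$, $(\eps,s)$ and $(s,\infty)$, and note that $c_*>-1$.
\end{proof}

\begin{lemma}\label{l:hidden}
For every $L>0$, the integral of $|x-y|^{-3}$ over the pairs $x,y\in LD$ with $[x,y]\not\subset LD$ is at most $CL$.
\end{lemma}

\begin{proof}
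By scaling we may take $L=1$. The signed distance to $\partial D$ is $C^2$ near $\partial D$. Thus, for such a pair with $\rho=|x-y|$ small, one of the two points lies within $C\rho^2$ of $\partial D$. These pairs contribute at most $C\int_0^1\rho^2\rho^{-3}\rho\,d\rho<\infty$. On the remaining pairs the integrand is bounded.
\end{proof}

We call $u:T\to\{\pm1\}$ a \emph{smooth pattern} if its jump set $\Gamma$ is a finite disjoint union of smooth closed curves. The components of $T\setminus\Gamma$ are its \emph{cells}. The Euler characteristic of a cell $Z$ satisfies $\chi(Z)\le1$, with equality exactly when $Z$ is a topological disk. A disk lifts isometrically to the plane, so it satisfies $4\pi|Z|\le|\partial Z|^2$. Moreover,
\begin{equation}\label{euler}
\sum_Z|\partial Z|=2P(u),\qquad\sum_Z\chi(Z)=\chi(T)=0.
\end{equation}
Every $u\in BV(T;\{\pm1\})$ is an $L^1$ limit of smooth patterns whose wall lengths converge to $P(u)$; see \cite[Theorem 13.8]{Mag}.

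The next inequality is classical in the plane \cite{N}. We include a proof for the torus based on the kinematic formula \cite{S}.

\begin{lemma}\label{l:tube}
Let $Z$ be a cell of a smooth pattern and $d=\dist(\cdot,\Gamma)$. Let $g:[0,\infty]\to[0,\infty)$ be non-increasing and vanish at infinity. If $Z$ is a disk, assume also that $g(t)=0$ for $t>|\partial Z|/2\pi$. Then
\begin{equation}\label{tube}
\int_Zg(d)\le\int_0^\infty g(t)\big(|\partial Z|-2\pi\chi(Z)t\big)\,dt.
\end{equation}
\end{lemma}

\begin{proof}
We may assume $\Gamma\ne\emptyset$. By the layer cake formula it suffices to show that
\begin{equation}\label{tube2}
|Z\cap\{d\le t\}|\le|\partial Z|\,t-\pi\chi(Z)t^2,
\end{equation}
where $t\le|\partial Z|/2\pi$ if $Z$ is a disk. The right-hand side is at least $\frac12|\partial Z|t$. Tildes will denote preimages in $\R^2$. If a component of $\widetilde Z$ lies in a closed ball of radius $t$, it projects isometrically onto $Z$. The divergence theorem then gives $|Z|\le\frac12|\partial Z|t$, and we are done.

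Otherwise, let $Y=T\setminus Z$ and $Y_x=\widetilde Y\cap\overline{B_t(x)}$. For a.e.\ $x$ the circle $\partial B_t(x)$ is transversal to $\partial\widetilde Y$. A bounded component of $\R^2\setminus Y_x$ would be a component of $\widetilde Z$ inside the ball. So $Y_x$ has no holes, and $\chi(Y_x)\ge1$ whenever $Y_x\ne\emptyset$.

By the Gauss-Bonnet formula, $2\pi\chi(Y_x)$ is the sum of three terms: the total signed curvature of $\partial\widetilde Y\cap B_t(x)$, the length of $\widetilde Y\cap\partial B_t(x)$ divided by $t$, and the sum of the exterior angles. Over $x\in T$, the first two integrate to $\pi t^2\cdot2\pi\chi(Y)$ and $2\pi|Y|$. For the third, parametrize $x$ by the position of a corner on $\partial Y$ and the angle $\alpha$ between the two outer normals there. The Jacobian is $t|\sin\alpha|$, so the integral is $t|\partial Z|\int_{-\pi}^\pi|\alpha\sin\alpha|\,d\alpha=2\pi t|\partial Z|$. Thus
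\[
|Y|+|Z\cap\{d\le t\}|\le\int_T\chi(Y_x)\,dx=|Y|+t|\partial Z|+\pi t^2\chi(Y).
\]
Since $\chi(Y)=-\chi(Z)$, this is \eqref{tube2}.
\end{proof}

To \emph{erase the bubbles of radius at most $t_0$} from a smooth pattern $u$, we reverse the sign on a disk cell of perimeter at most $2\pi t_0$, and repeat while such a cell exists. Each step removes one curve, so the process ends with a smooth pattern $v$. If $Z_i$ are the disks used and $p=\sum_i|\partial Z_i|$, then
\begin{equation}\label{erase}
P(v)=P(u)-p,\qquad\|u-v\|_{L^1}\le2\sum_i|Z_i|\le t_0\,p.
\end{equation}
Let $d$ be the distance to the jump set of $v$. For non-increasing $g\ge0$ that vanishes on $(t_0,\infty]$, \eqref{tube} and \eqref{euler} yield
\begin{equation}\label{tubesum}
\int_Tg(d)\le2P(v)\int_0^{t_0}g(t)\,dt.
\end{equation}

\section{Proof of Theorem \ref{t:red}}\label{s:red}

Constants in this section depend only on $\gamma$ and $D$. For $f\in H^1(\ell D;[-1,1])$, extended by zero, let
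\[
\cE_0(f):=\delta\int_{\ell D}\Big(\frac12|\nabla f|^2+W(f)\Big)-\frac\gamma2N(f).
\]
By \eqref{Nf},
\[
\cE_0(f)-\cE_0(1)-\delta E(f)=\frac{\gamma\delta^2}{16\pi}\int_{\ell D}\int_{\ell D}\Big(1-\kappa\Big(\frac{|x-y|}\delta\Big)\Big)\frac{(f(x)-f(y))^2}{|x-y|^3}\,dx\,dy.
\]
For pairs with $[x,y]\subset\ell D$ we use the first bound in \eqref{A} and $\int_0^\infty(1-\kappa)<\infty$. For the other pairs we use Lemma \ref{l:hidden}. This gives
\begin{equation}\label{E0E}
0\le\cE_0(f)-\cE_0(1)-\delta E(f)\le C\delta^3\|\nabla f\|_{L^2(\ell D)}^2+C\delta^2\ell.
\end{equation}
If $|\psi|\le1$ and $\psi=0$ outside $\Sigma$, then $|N(f+\psi)-N(f)|\le5|\Sigma|$, because $|Bf|\le2$ and $0\le B\le1$. In particular,
\begin{equation}\label{E1}
|\cE(1)-\cE_0(1)|\le C\delta^2\ell.
\end{equation}
Part (ii) follows from these estimates upon adding the local energy in $\Omega\setminus\Omega_0$.

For part (i), let $\phi_1$ be the truncation of $\phi$ to $[-1,1]$, and write
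\[
\phi=f+\zeta+\xi+\psi,\qquad\zeta=(\phi_1-f)1_{\Omega_0},\quad\xi=\phi-\phi_1,\quad\psi=\phi_11_{\Omega\setminus\Omega_0}.
\]
In $\Omega$ we have $|\nabla\phi|^2=|\nabla\phi_1|^2+|\nabla\xi|^2$ and $W(\phi)\ge W(\phi_1)+\xi^2+\frac14\xi^4$. The function $\zeta$ has zero $z$-average. Jensen's inequality, Poincar\'e's inequality in $z$ and $W''\ge-1$ therefore give
\begin{multline}\label{loc}
\int_\Omega\Big(\frac12|\nabla\phi|^2+W(\phi)\Big)\ge\delta\int_{\ell D}\Big(\frac12|\nabla f|^2+W(f)\Big)\\
+\frac12\Big(\frac{\pi^2}{\delta^2}-1\Big)\|\zeta\|^2+\int_\Omega\Big(\frac12|\nabla\xi|^2+\xi^2+\frac14\xi^4\Big).
\end{multline}
For the non-local term, Lemma \ref{l:slab} gives
\[
N(\phi)-N(f)\le2\|Bf\|(\|\zeta\|+\|\xi\|)+4|\Sigma|+3\big(\|\zeta\|^2+\|\xi\|\,\|B\xi\|+|\Sigma|\big).
\]
By Young's inequality and \eqref{B},
\begin{align*}
\frac\gamma2\big(N(\phi)-N(f)\big)&\le\frac12\|\xi\|^2+C\big(\|\zeta\|^2+\|Bf\|^2+\|B\xi\|^2+|\Sigma|\big)\\
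&\le\frac12\|\xi\|^2+C\Big(\|\zeta\|^2+\delta^3\|\nabla f\|_{L^2(\ell D)}^2+\delta^2\|\nabla\xi\|_{L^2(\Omega)}^2+\int_\Sigma(1+\xi^2)\Big).
\end{align*}
On $\Sigma$ we use $C\xi^2\le\frac14\xi^4+C^2$. Subtracting from \eqref{loc}, we find for small $\delta$ that
\[
\cE(\phi)\ge\cE_0(f)+\frac12\|\zeta\|^2+\frac12\|\xi\|^2-C\delta^3\|\nabla f\|_{L^2(\ell D)}^2-C\delta^2\ell.
\]
Since $\phi-f=\zeta+\xi$ in $\Omega_0$, part (i) follows from \eqref{E0E} and \eqref{E1}.\qed

\section{Proof of Theorem \ref{t:gamma}}\label{s:gamma}

The main task is to compute the non-local energy at the scale of the wall width. Let $b(s)=(1-s^2)/\sqrt2$, so that $W=b^2/2$ and $\int_{-1}^1b=\sigma_0$. The wall profile $q(t)=\tanh(t/\sqrt2)$ solves $q'=b(q)$. Put
\[
j(t):=\int_\R(q(s+t)-q(s))^2\,ds,\qquad A_*(\rho):=\frac14\int_0^{\pi/2}j(\rho\cos\alpha)\,d\alpha.
\]

\begin{lemma}\label{l:core}
Suppose that $|f_\eps|\le1$, $f_\eps\to u\in BV(T;\{\pm1\})$ in $L^1$, and $M_\eps(f_\eps)\to P(u)$. Then, for every $R>0$,
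\[
\int_0^{R\eps}A_{f_\eps}(\rho)\frac{d\rho}{\rho^2}\to P(u)\int_0^RA_*(\rho)\frac{d\rho}{\rho^2}.
\]
\end{lemma}

\begin{proof}
Let $\Gamma$ be the reduced boundary of $\{u=1\}$ and $\nu$ its inner normal. It suffices to show, for fixed $\rho>0$ and $e\in\mathbb S^1$, that
\begin{equation}\label{incr}
\frac1\eps\int_T(f_\eps(x+\eps\rho e)-f_\eps(x))^2\,dx\to\int_\Gamma j(\rho\,e\cdot\nu).
\end{equation}
Indeed, the left-hand side is at most $C\rho^2$, so we may integrate in $e$ and $\rho$ by dominated convergence.

For $X\in C^1(T\times[-1,1];\R^2)$, taking a primitive in the second variable and integrating by parts gives
\begin{equation}\label{weak}
\int_TX(x,f_\eps)\cdot\nabla f_\eps\to\int_\Gamma\int_{-1}^1X(x,s)\cdot\nu\,ds.
\end{equation}
Choose $n\in C^1(T;\R^2)$ with $|n|\le1$ and $\beta:=\int_\Gamma(1-n\cdot\nu)\le1$. Set $Y_\eps=\eps\nabla f_\eps-b(f_\eps)n$. By \eqref{weak},
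\begin{equation}\label{bog}
\frac1{2\eps}\int_T\big(|Y_\eps|^2+b(f_\eps)^2(1-|n|^2)\big)=\sigma_0M_\eps(f_\eps)-\int_Tb(f_\eps)\,n\cdot\nabla f_\eps\to\sigma_0\beta.
\end{equation}

The flow of $y'=b(y)$ is $\Phi_t(s)=(s+q(t))/(1+sq(t))$. For a.e.\ $x$, the function $y(t)=f_\eps(x+\eps te)$ solves $y'=b(y)\,e\cdot n+e\cdot Y_\eps$, with $n$ and $Y_\eps$ evaluated at $x+\eps te$. We compare it with $\Phi_{te\cdot n(x)}(f_\eps(x))$ by Gronwall's inequality and integrate in $x$:
\begin{equation}\label{gron}
\frac1\eps\int_T\big(f_\eps(\cdot+\eps\rho e)-\Phi_{\rho e\cdot n}(f_\eps)\big)^2\le C\Big(\frac1\eps\int_T|Y_\eps|^2+\eps\|\nabla n\|_\infty^2\Big)\le C\beta+o(1).
\end{equation}
Here and below $C$ does not depend on $n$ or $\eps$.

The function $G(s,t)=(\Phi_t(s)-s)^2/b(s)^2=2q(t)^2/(1+sq(t))^2$ is smooth on $[-1,1]\times\R$, and $\int_{-1}^1G(s,t)b(s)\,ds=j(t)$. By \eqref{bog}, the function
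\[
\eps^{-1}b(f_\eps)^2-b(f_\eps)\,n\cdot\nabla f_\eps=\eps^{-1}\big(b(f_\eps)^2(1-|n|^2)-b(f_\eps)\,n\cdot Y_\eps\big)
\]
has $L^1$ norm at most $C\sqrt\beta+o(1)$. Hence \eqref{weak} yields
\[
\frac1\eps\int_T\big(\Phi_{\rho e\cdot n}(f_\eps)-f_\eps\big)^2=\int_TG(f_\eps,\rho\,e\cdot n)\frac{b(f_\eps)^2}\eps=\int_\Gamma j(\rho\,e\cdot n)\,n\cdot\nu+O(\sqrt\beta)+o(1).
\]
Combine this with \eqref{gron}, let $\eps\to0$, and then let $n\to\nu$ in $L^1(\Gamma)$. This proves \eqref{incr}.
\end{proof}

\begin{lemma}\label{l:const}
As $R\to\infty$, we have $c(R):=c_*+\ln R-\int_0^RA_*(\rho)\rho^{-2}d\rho\to c_0$.
\end{lemma}

\begin{proof}
Let $X$ be the difference of two independent random variables with density $q'/2$. Then $j(t)=4\,\mathbb E(|t|-|X|)_+$, and so
\[
\frac14\int_0^Sj(t)\frac{dt}{t^2}=\ln S-1-\mathbb E\ln|X|+o(1)\qquad\text{as }S\to\infty.
\]
Using
\begin{equation}\label{cos}
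\int_0^{\pi/2}\cos\alpha\,\ln\cos\alpha\,d\alpha=\ln2-1,
\end{equation}
we obtain $c(R)\to c_*+2-\ln2+\mathbb E\ln|X|$. The characteristic function of $X$ at $k$ is $y^2/\sinh^2y$, where $y=\pi k/\sqrt2$. Also $\ln|X|=\int_0^\infty(\cos k-\cos kX)\,dk/k$, with partial integrals bounded by $2|\ln|X||$. Since $y/\sinh^2y$ has the primitive $\ln\sinh y-y\coth y$,
\[
\mathbb E\ln|X|=\lim_{h\to0}\Big(\int_h^\infty\frac{\cos k}k\,dk-\int_{\pi h/\sqrt2}^\infty\frac{y\,dy}{\sinh^2y}\Big)=\ln(\sqrt2\,\pi)-1-\gamma_E.
\]
The limit of $c(R)$ is therefore $1+\ln(2/\pi)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:gamma}]
(i) By \eqref{coer} with $s=e^{-3}$, the numbers $M_\eps=M_\eps(f_\eps)$ are bounded. By the Modica-Mortola theorem \cite{Mod}, along a subsequence $f_\eps\to u\in BV(T;\{\pm1\})$ and $M_\eps\to M_0\ge P(u)$. For fixed $R$ and small $\eps$,
\[
F_\eps(f_\eps)=(c_*+\ln R)M_\eps-\int_0^{R\eps}A_{f_\eps}\frac{d\rho}{\rho^2}+\int_{R\eps}^1(\rho M_\eps-A_{f_\eps})\frac{d\rho}{\rho^2}-\int_1^\infty A_{f_\eps}\frac{d\rho}{\rho^2}.
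\]
By \eqref{A}, the integrand over $(R\eps,1)$ is non-negative, and the other three terms are bounded. Fatou's lemma shows that $\int_0^1(\rho M_0-A_u)\rho^{-2}d\rho<\infty$. Since $A_u\le\rho P(u)$, this forces $M_0=P(u)$. Lemma \ref{l:core} now applies and gives
\[
\liminf F_\eps(f_\eps)\ge F_0(u)+(c(R)-c_0)P(u).
\]
Letting $R\to\infty$ completes the proof of (i).

(ii) Take smooth patterns $u_\eps$ with $\|u_\eps-u\|_{L^1}\le\eps$ and $P(u_\eps)\le P(u)+\eps$. Let $t_\eps=\Lambda_\eps^{1/2}$, and erase the bubbles of radius at most $\eps t_\eps$. This produces $v_\eps$, $p_\eps$ and $d$ as in \eqref{erase} and \eqref{tubesum}. Define
\[
f_\eps=v_\eps\min\{1,\,q(d/\eps)/q(t_\eps)\}.
\]
Both $|f_\eps-v_\eps|$ and the integrand of $M_\eps(f_\eps)$ are non-increasing functions of $d$ that vanish for $d>\eps t_\eps$. By \eqref{tubesum} and \eqref{erase},
\[
M_\eps(f_\eps)\le\frac{P(v_\eps)}{q(t_\eps)^2}\le P(u)-p_\eps+o(\Lambda_\eps^{-1}),\qquad\|f_\eps-u\|_{L^1}\le C\eps(1+t_\eps p_\eps).
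\]
Thus $f_\eps\to u$, and $M_\eps(f_\eps)\to P(u)$ by the Modica-Mortola lower bound. We use Lemma \ref{l:core} for $\rho<R\eps$, and $A_{f_\eps}\ge A_u-\pi\|f_\eps-u\|_{L^1}$ for $\rho>R\eps$. The result is
\[
F_\eps(f_\eps)\le F_0(u)+(c(R)-c_0)P(u)-\Lambda_\eps p_\eps+\frac CR(1+t_\eps p_\eps)+o(1).
\]
Since $t_\eps=o(\Lambda_\eps)$, the claim follows by letting $\eps\to0$ and then $R\to\infty$.
\end{proof}

\section{Proof of Theorem \ref{t:stripes}}\label{s:stripes}

For $m>0$ and $u\in L^2(T)$, define
\[
I_m(V,u):=\int_T\big(|\nabla V|^2+m^2(V-u)^2\big),\qquad Q_m(u):=\min_{V\in H^1(T)}I_m(V,u).
\]
The form $Q_m$ has symbol $m^2|k|^2/(|k|^2+m^2)$. If $G_m>0$ is the fundamental solution of $-\Delta+m^2$ in $\R^2$, it follows that
\begin{equation}\label{QG}
Q_m(u)=\frac{m^4}2\int_T\int_{\R^2}G_m(y)(u(x+y)-u(x))^2\,dy\,dx.
\end{equation}
For $u\in BV(T;\{\pm1\})$ we set
\[
\cD_m(u):=m^2\sech^2m\,|T|+2\mu_mP(u)-Q_m(u),\qquad\mu_m:=m\tanh m-m^2\sech^2m>0.
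\]

\begin{proposition}\label{p:Y}
For all $m>0$ we have $\cD_m(u)\ge0$, with equality if $u\in\cS$. For all $R,\theta>0$ there is $K'$, independent of $T$ and $u$, such that
\begin{equation}\label{stabY}
\int_T\Theta_R[u]\le\theta|T|+K'\cD_m(u)\qquad\text{for all }m\in[1,2].
\end{equation}
\end{proposition}

\begin{proof}
By approximation we may assume that $u$ is a smooth pattern.

\emph{Step 1: the trial potential in one cell.} For $0<a\le1$ and $t\ge0$, let
\[
h_a(t):=1-\frac{\cosh(m(a-t)_+)}{\cosh ma}.
\]
Then $h_a(0)=0$, $0\le h_a\le1-\sech m$, and
\[
(h_a')^2+m^2(1-h_a)^2=m^2\sech^2ma+g_a,\qquad g_a(t):=2m^2\,\frac{\sinh^2(m(a-t)_+)}{\cosh^2ma}.
\]
The function $g_a$ is non-increasing, and
\[
\int_0^ag_a\,dt=m\tanh ma-am^2\sech^2ma,\qquad2\int_0^atg_a\,dt=\tanh^2ma-m^2a^2\sech^2ma.
\]
For $u\in\cS$, the function $uh_1(d)$ solves $-\Delta V+m^2(V-u)=0$, and the formulas above give $\cD_m(u)=0$.

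Let $Z$ be a cell of any smooth pattern, and put $\varrho=|\partial Z|/2\pi$. If $Z$ is a disk, suppose that $a\le\varrho$. By Lemma \ref{l:tube},
\begin{multline}\label{J}
\int_Z\big(|\nabla h_a(d)|^2+m^2(1-h_a(d))^2\big)\\
\le J_a(Z):=m^2\sech^2ma\,|Z|+\int_0^ag_a(t)\big(|\partial Z|-2\pi\chi(Z)t\big)\,dt.
\end{multline}
We use the last expression to define $J_a(Z)$ for every $a\in(0,1]$.

Now let $Z$ be a disk with $\varrho\le1$, and put $\xi=m\varrho$. If $|Z|$ is replaced by its upper bound $\pi\varrho^2$, then $J_a(Z)$ becomes $\pi H(ma)$, where
\[
H(s):=(s-\xi)^2\sech^2s+2\xi\tanh s-\tanh^2s.
\]
The coefficient of $|Z|$ is positive in $J_\varrho$ and non-positive in $J_1-J_\varrho$. Therefore
\begin{equation}\label{JH}
J_\varrho(Z)\le\pi H(\xi),\qquad J_1(Z)-J_\varrho(Z)\ge\pi\big(H(m)-H(\xi)\big).
\end{equation}
With $y=\tanh m-\tanh\xi=\sinh(m-\xi)\sech m\sech\xi$, we have
\[
H(m)-H(\xi)=(m-\xi)^2\sech^2m-y^2+2y(\xi-\tanh\xi).
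\]
If $\varrho\ge\frac12$, then $m-\xi\le\xi$, so that $\sinh(m-\xi)\le(m-\xi)\cosh\xi$ and $y\le(m-\xi)\sech m$. Also $y\ge(m-\xi)\sech^2m$. Hence
\begin{equation}\label{medium}
J_1(Z)-J_\varrho(Z)\ge c_m\pi(1-\varrho)\ge c_m(1-\varrho)|Z|\qquad\text{if }\tfrac12\le\varrho\le1,
\end{equation}
where $c_m=2m\sech^2m\,(\frac m2-\tanh\frac m2)>0$.

\emph{Step 2: summation over the cells.} Erase the bubbles of radius at most $\frac12$ from $u$. Let $v$, $Z_i$, $p$ and $d$ be as in \eqref{erase} and \eqref{tubesum}. On each cell of $v$, set $a=\min\{1,\varrho\}$ if the cell is a disk and $a=1$ otherwise. The function $V=vh_a(d)$ vanishes on the walls of $v$, so it is Lipschitz on $T$. By \eqref{euler}, the sum of $J_1(Z)$ over the cells of $v$ is $m^2\sech^2m\,|T|+2\mu_mP(v)$. Thus \eqref{J} and \eqref{medium} give
\begin{equation}\label{sum}
I_m(V,v)\le m^2\sech^2m\,|T|+2\mu_mP(u)-2\mu_mp-c_m\int_T(1-a).
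\end{equation}

\emph{Step 3: the erased bubbles.} First let $m\le2$. Since $u^2=v^2$, \eqref{erase} gives
\begin{equation}\label{smallm}
I_m(V,u)-I_m(V,v)=2m^2\int_TV(v-u)\le m^2(1-\sech m)\,p.
\end{equation}
We claim that $m^2(1-\sech m)<2\mu_m$. Put $c=\cosh m$. For $m\le2$ we have $c<3.8$ and $c-1\le0.7m^2$, so $m^{-1}\sinh m\ge1+m^2/6\ge1+(c-1)/4.2$. Consequently
\[
\frac{2\mu_mc^2}{m^2}=2\Big(c\,\frac{\sinh m}m-1\Big)\ge(c-1)\Big(2+\frac c{2.1}\Big)>(c-1)c,
\]
which is the claim. Since $Q_m(u)\le I_m(V,u)$, \eqref{sum} and \eqref{smallm} imply $\cD_m(u)\ge0$.

Now let $m\ge2$. For a function with two values that differ by $2$, the square of an increment is twice its modulus. So \eqref{QG} and the triangle inequality give
\begin{equation}\label{subadd}
Q_m(u)\le Q_m(v)+\sum_iQ_m(2\cdot1_{Z_i}).
\end{equation}
Fix $Z=Z_i$, with $\varrho\le\frac12$ and $\xi=m\varrho$, and let $d_Z=\dist(\cdot,\partial Z)$. We test $Q_m(2\cdot1_Z)$ with $se^{-md_Z}$ outside $Z$ and $s+(2-s)h_\varrho(d_Z)$ inside. The exterior has Euler characteristic $-1$. By Lemma \ref{l:tube}, \eqref{J} and \eqref{JH},
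\[
Q_m(2\cdot1_Z)\le\pi\min_s\big(s^2(2\xi+1)+(2-s)^2H(\xi)\big)=\frac{4\pi(2\xi+1)H(\xi)}{2\xi+1+H(\xi)}.
\]
If $\xi\le1$, we use $H(\xi)\le\xi^2$ and obtain the bound $4\pi\xi\cdot\frac34$. If $\xi\ge1$, we use $H(\xi)\le2\xi-1$ and obtain $4\pi\xi(1-\frac1{4\xi^2})$. Since $m\ge2$, $\xi\le m/2$ and $4\pi\xi=2m|\partial Z|$, in both cases
\[
Q_m(2\cdot1_Z)\le2m(1-m^{-2})|\partial Z|.
\]
On the other hand, $\mu_m/m\ge1-(2+4m)e^{-2m}\ge1-m^{-2}$, because $m^2(2+4m)e^{-2m}\le40e^{-4}<1$ for $m\ge2$. The sum in \eqref{subadd} is therefore at most $2\mu_mp$, and \eqref{sum} again yields $\cD_m(u)\ge0$.

\emph{Step 4: stability.} Let $m\in[1,2]$, and let $V_0$ minimize $I_m(\cdot,u)$. Then $I_m(V,u)-Q_m(u)\ge\int_T(V-V_0)^2$. By \eqref{sum}, \eqref{smallm}, the strict inequality in Step 3 and \eqref{erase},
\begin{equation}\label{defect}
\int_T\varphi\le C\cD_m(u),\qquad\varphi:=(V-V_0)^2+(1-a)+|u-v|,
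\end{equation}
with a universal $C$. Also $P(u)\le C(\cD_m(u)+|T|)$, since $Q_m(u)\le m^2|T|$.

We claim that for each $t\in(0,\frac12]$ there is $n=n(R,\theta,t)$ such that
\begin{equation}\label{claim}
d(x)\ge t\quad\text{and}\quad\int_{B_n(x)}\varphi\le\frac1n\qquad\Longrightarrow\qquad\Theta_R[u](x)\le\frac\theta2.
\end{equation}
Suppose not. Take a counterexample for each $n$, lift it to $\R^2$ and translate it so that $x=0$. The functions $r_n=v_n\min\{d_n,1\}$ are $1$-Lipschitz. Along a subsequence, $m_n\to m$, $r_n\to r$ locally uniformly, and $u_n\rightharpoonup u_\infty$ weakly-$*$ in $L^\infty$. We have $r(0)\ne0$, and $u_n\to\sgn r$ in $L^1_{loc}(\{r\ne0\})$. Passing to the limit in nearest points shows that $|r|=\dist(\cdot,\{r=0\})$ wherever $|r|<1$.

Since $h_a$ is Lipschitz in $a$, both $V_n$ and $V_{0,n}$ converge in $L^1_{loc}$ to $V_\infty=(\sgn r)h_1(|r|)$. Therefore
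\begin{equation}\label{limit}
-\Delta V_\infty+m^2(V_\infty-u_\infty)=0\qquad\text{in }\R^2.
\end{equation}
In particular $V_\infty\in C^1(\R^2)$, and $V_\infty$ is real analytic on $\{r\ne0\}$.

Let $O$ be a component of $\{r\ne0\}$, say with $r>0$. The constant $h_1(1)<1$ does not solve \eqref{limit} in $O$, so $O$ contains a ball on which $0<r<1$. On this ball $r$ is smooth and $|\nabla r|=1$, and \eqref{limit} reduces to $h_1'(r)\Delta r=0$. Hence $\Delta r=0$ and $2|\nabla^2r|^2=\Delta|\nabla r|^2=0$. So $r=e\cdot x+s$ on the ball, with $|e|=1$. By analyticity,
\[
V_\infty(x)=1-\frac{\cosh(m(1-e\cdot x-s))}{\cosh m}\qquad\text{throughout }O.
\]
As $V_\infty$ is positive in $O$ and vanishes on $\partial O$, the set $O$ is the strip $\{0<e\cdot x+s<2\}$.

Thus all components of $\{r\ne0\}$ are strips of width $2$. They are disjoint, hence parallel. The gradient of the $C^1$ function $V_\infty$ does not vanish on their boundaries, so each strip has on both sides an adjacent strip of the opposite sign. It follows that $\sgn r\in\cS$ and that $u_n\to\sgn r$ in $L^1_{loc}(\R^2)$. This contradiction proves \eqref{claim}.

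By \eqref{tubesum} and Markov's inequality, the hypotheses of \eqref{claim} fail on a subset of $T$ of measure at most $2tP(u)+\pi n^3\int_T\varphi$. Since $\Theta_R[u]\le2$,
\[
\int_T\Theta_R[u]\le\frac\theta2|T|+Ct\big(|T|+\cD_m(u)\big)+Cn^3\cD_m(u).
\]
Choosing $t$ with $Ct\le\theta/2$ proves \eqref{stabY}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:stripes}]
We first note that if $\cD_m(u)=0$ for some $m\in[1,2]$, then $\Theta_R[u]\equiv0$ for every $R$ by \eqref{stabY}. Hence $u\in\cS$.

By \eqref{Nf}, the form $2\pi^{-1}\delta^2S_\delta$ has the same symbol as the restriction of $N$ to $z$-independent functions. By Plancherel's formula in $z$, this symbol is
\[
\frac1\pi\int_0^\infty\frac{|k|^2}{|k|^2+m^2}\,\frac{4\sin^2(m\delta/2)}{m^2}\,dm.
\]
With $\vartheta_\delta(m)=\frac12\big(\frac{\sin(m\delta/2)}{m\delta/2}\big)^2$, this says that $S_\delta=\int_0^\infty\vartheta_\delta(m)Q_m\,m^{-2}dm$. Therefore
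\begin{equation}\label{super}
e_\delta|T|+\tau_\delta P(u)-S_\delta(u)=\int_0^\infty\vartheta_\delta(m)\,\cD_m(u)\,\frac{dm}{m^2},
\end{equation}
where $e_\delta=\int_0^\infty\vartheta_\delta\sech^2m\,dm$ and $\tau_\delta=2\int_0^\infty\vartheta_\delta\mu_mm^{-2}dm$ are finite. The right-hand side of \eqref{super} is non-negative, and it vanishes exactly when $u\in\cS$. This proves (i) when $P(u)=|T|/2$. The general case follows by a dilation, since $\delta$ is arbitrary.

For (ii), we first evaluate $F_0$ at $u\in\cS$. In this case $P(u)=|T|/2$ and
\[
A_u(\rho)=P(u)\int_0^{\pi/2}\dist(\rho\cos\alpha,4\mathbb Z)\,d\alpha,
\]
which equals $\rho P(u)$ for $\rho\le1$. For $0<c\le1$, integration by parts and Wallis' product give
\[
\int_1^\infty\dist(\rho c,4\mathbb Z)\frac{d\rho}{\rho^2}=c\Big(1+\ln\frac2c+\sum_{n\ge1}(-1)^n\ln\frac{n+1}n\Big)=c\Big(1+\ln\frac4{\pi c}\Big).
\]
By \eqref{cos}, $\int_1^\infty A_u\rho^{-2}d\rho=(c_0+1)P(u)$. Hence $F_0(u)=-|T|/2$.

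For any $u$, monotone convergence shows that
\[
\tau_\delta'P(u)-S_\delta(u)\to F_0(u)\quad\text{as }\delta\to0,\qquad\tau_\delta':=c_0+\int_0^1\kappa(\rho/\delta)\frac{d\rho}\rho.
\]
Also $e_\delta\to\frac12$. Applying \eqref{super} to a pattern in $\cS$, we deduce that $\tau_\delta-\tau_\delta'\to0$. For general $u$, Fatou's lemma in \eqref{super} then gives
\[
F_0(u)+\frac12|T|\ge\frac12\int_0^\infty\cD_m(u)\frac{dm}{m^2}\ge\frac14\min_{1\le m\le2}\cD_m(u).
\]
All assertions of (ii) now follow from Proposition \ref{p:Y}.
\end{proof}

\section{Remaining proofs}\label{s:rest}

\begin{proof}[Proof of Theorem \ref{t:ground}]
Let $L=\eps\ell=2\ell/w_\delta$ and $U=LD$, and put
\[
\mathcal H(\phi):=\frac\eps{\eta\delta}\big(\cE(\phi)-\cE(1)\big).
\]
Given $\phi\in H^1(\Omega)$, let $f$ be as in Theorem \ref{t:red}(i). Let $g=f(\cdot/\eps)$ on $U$, with $g=0$ elsewhere, and let $M=M_\eps(g)$, computed on $U$. We rescale the estimate of Theorem \ref{t:red}(i), drop the last term of \eqref{E2} and use Lemma \ref{l:hidden}. This gives
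\begin{equation}\label{H}
\mathcal H(\phi)\ge F_\eps(g;U)-C\delta M-CL+\frac\eps{4\eta}\|\bar\phi-f\|_{L^2(\ell D)}^2.
\end{equation}

\emph{Small samples.} Let $L\to0$. Since $L\ge\eps$, we may take $s=L$ in \eqref{coer}. For small $\delta$ we get
\[
\mathcal H(\phi)\ge\Big(\ln\frac1L-3\Big)M-CL+\frac\eps{4\eta}\|\bar\phi-f\|_{L^2(\ell D)}^2.
\]
Thus $-CL\le\inf\mathcal H\le0$, which is the energy estimate in (i). If $\mathcal H(\phi_\delta)\le CL$, then $M/L\to0$ and $\|\bar\phi_\delta-f\|^2_{L^2(\ell D)}\le C\delta\ell=o(\ell^2)$. By \eqref{MM}, the function $\tilde f=f(\ell\,\cdot)$ satisfies
\[
\int_D\big(|\nabla\Psi(\tilde f)|+\ell\,W(\tilde f)\big)\le CM/L\to0.
\]
By Poincar\'e's inequality, along a subsequence $\tilde f$ converges to a constant on each component of $D$. This constant is a zero of $W$, and (i) follows.

\emph{Large samples: upper bound.} From now on $L\to\infty$. Let $g_\eps$ be a recovery sequence from Theorem \ref{t:gamma}(ii) for a pattern in $\cS$ on $T=\R^2/(4\mathbb Z)^2$. Apply Theorem \ref{t:red}(ii) to $f_y(x)=g_\eps(\eps x+y)$, and average over $y\in T$. Since $M_\eps(g_\eps)\le C$, at each point $x$ the averages of $|\nabla f_y|^2$ and $1-f_y^2$ are at most $C\eps$ and $C\sqrt\eps$, respectively. In the rescaled double integral, a displacement $h$ has weight $|U\cap(U+h)|\ge|U|-C\min\{|h|L,L^2\}$. Using also \eqref{omega}, we obtain
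\[
\inf\mathcal H\le\frac{|U|}{|T|}F_\eps(g_\eps;T)+C\int_0^\infty A_{g_\eps}(\rho)\min\{\rho L,L^2\}\frac{d\rho}{\rho^2}+C\sqrt\eps\,L\ln\frac L{\eps\delta}+C\delta L^2+CL.
\]
The integral is $O(L\ln L)$ by \eqref{A}, and $\sqrt\eps\,|\ln(\eps\delta)|\to0$. Hence
\begin{equation}\label{ub}
\inf\mathcal H\le\big(-\tfrac12+o(1)\big)|U|.
\end{equation}

\emph{Large samples: lower bound and structure.} It suffices to consider $\phi$ with $\mathcal H(\phi)\le0$. Then \eqref{H} and \eqref{coer} with $s=e^{-3}$ give
\begin{equation}\label{apriori}
M\le C|U|,\qquad\|\bar\phi-f\|_{L^2(\ell D)}^2\le C\eta\eps\ell^2.
\end{equation}
Fix $R,\theta>0$, take $K$ from \eqref{stab}, and fix a side length $S\ge2$. On the torus $T=\R^2/(2S\mathbb Z)^2$, the functional $h\mapsto\int_T\Theta_R[h]$ is bounded and $L^1$-continuous on $\{|h|\le1\}$. Theorem \ref{t:gamma}(i) and \eqref{stab} therefore imply
\[
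\liminf_{\eps\to0}\ \inf_{|h|\le1}\Big(F_\eps(h;T)-\frac1K\int_T\Theta_R[h]\Big)\ge-\Big(\frac12+\frac\theta K\Big)|T|.
\]
If $Q\subset U$ is a square of side $S$, even reflection of $g|_Q$ gives a function $h$ on $T$ with $F_\eps(h;T)\le4F_\eps(g;Q)$. Moreover $\Theta_R[h]=\Theta_R[g]$ at the points of $Q$ whose distance from $\partial Q$ exceeds $R$. Thus, uniformly in $Q$ and $g$,
\begin{equation}\label{square}
F_\eps(g;Q)\ge-\frac12|Q|+\frac1K\int_Q\big(\Theta_R[g]-\theta\big)-CRS-o(1).
\end{equation}

Now tile the plane by squares of side $S$. A uniformly random translate of the grid separates two points at distance $\rho$ with probability at most $\min\{1,2\rho/S\}$. By \eqref{A} and \eqref{apriori}, some translate satisfies
\[
\sum_QF_\eps(g;U\cap Q)-F_\eps(g;U)\le\int_0^\infty\min\Big\{1,\frac{2\rho}S\Big\}A_g(\rho)\frac{d\rho}{\rho^2}\le C\,\frac{\ln S}S\,|U|.
\]
The squares that meet $\partial U$ have total area $o(|U|)$. By \eqref{coer} they contribute at least $-o(|U|)$ to the sum. Summing \eqref{square} over the other squares and using \eqref{H} and \eqref{apriori}, we arrive at
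\begin{equation}\label{final}
\frac{\mathcal H(\phi)}{|U|}+\frac12\ge\frac1K\Big(\frac1{|U|}\int_U\Theta_R[g]-\theta\Big)-C\,\frac{R+\ln S}S-o(1).
\end{equation}
The constants $C$ and $K\ge1$ do not depend on $S$. We let $\delta\to0$, then $S\to\infty$, and finally $\theta\to0$. Together with \eqref{ub}, this shows that $\inf\mathcal H/|U|\to-\frac12$. Since $\eta\delta|U|/(2\eps)=\gamma\delta^2|\ell D|/(\pi w_\delta)$, we have proved \eqref{asym}.

For the almost minimizers $\phi_\delta$ in (ii), the left-hand side of \eqref{final} tends to zero. The same order of limits gives $|U|^{-1}\int_U\Theta_R[g]\to0$. Finally, $\int_U|\Theta_R[v_\delta]-\Theta_R[g]|\le\|v_\delta-g\|_{L^1}=o(|U|)$ by \eqref{apriori}. This proves \eqref{local}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:lambda}]
In this scaling $w_\delta=2^{-1/2}\pi^2e^{-\gamma_E}\ell^{\lambda_c/\lambda}$. So $\ell/w_\delta\to0$ if $\lambda<\lambda_c$, and $\ell/w_\delta\to\infty$ if $\lambda>\lambda_c$. By \eqref{E1}, \eqref{Nf} and \eqref{omega}, we have $|\cE(1)|\le C\delta^2\ell\ln(\ell/\delta)$. For $\lambda>\lambda_c$ this is $o(\delta^2\ell^{2-\lambda_c/\lambda})$, and the formula follows from \eqref{asym}.
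\end{proof}

\end{document}
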